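\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\renewcommand{\a}{\alpha}
\renewcommand{\d}{\delta}
\renewcommand{\l}{\lambda}
\newcommand{\D}{\Delta}
\newcommand{\vare}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sq}{\mathbb S}
\newcommand{\BH}{\mathbf H}
\newcommand{\BB}{\mathbf B}
\newcommand{\BA}{\mathbf A}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\CH}{\mathcal H}
\newcommand{\CF}{\mathcal F}
\newcommand{\CY}{\mathcal Y}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[A sharp lower estimate in $2D$]{On the sharp lower estimate for the number of bound states of two-dimensional Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35P15; 35J10; 58J50}
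\keywords{Schr\"odinger operator on $\R^2$; bound states; Hersch's inequality; spectral zeta function}

\begin{abstract}
Let $N_-(\BH_{\a V})$ be the number of bound states of the operator $\BH_{\a V}=-\D-\a V$ on $\R^2$. We average this number over any interval $(0,\a)$ of coupling constants, with the weight $\a^{-2}$. We prove that, among all real potentials with a given positive integral, the average is smallest for $c(1+|x|^2)^{-2}$. This gives a universal lower estimate with the Weyl constant. In geometric terms, among all metrics of a given area on the two-sphere, the round one minimizes $\sum_{k=1}^n\l_k^{-1}$ for every $n$. For $n\le3$ this is Hersch's theorem. It follows that the round metric minimizes the spectral zeta function at every point $s>1$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Preliminaries}
Consider the Schr\"odinger operator
\[
\BH_{\a V}=-\D-\a V,\qquad \a>0,
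\]
on $\R^2$. The potential $V\in L_1(\R^2)$ is real, and
\begin{equation}\label{mass}
m:=\frac1{4\pi}\int_{\R^2}V\,dx>0.
\end{equation}
By $N_-(\BH_{\a V})$ we mean the supremum of the dimensions of the subspaces in $C_0^\infty(\R^2)$ on which the form $\int(|\nabla u|^2-\a V|u|^2)dx$ is negative definite. This is the number of bound states whenever the operator is defined by closing the form, and the definition makes sense in the other cases too. For sufficiently regular $V\ge0$ one has the Weyl law
\begin{equation}\label{weyl}
N_-(\BH_{\a V})\sim m\a,\qquad \a\to\infty.
\end{equation}

In dimensions $d\ge3$ the Cwikel--Lieb--Rozenblum inequality bounds the number of bound states from above by a multiple of the Weyl term. In the plane this is false, and the upper estimates of \cite{S,BL,LS,Sh,GN} involve further characteristics of $V$. Birman and Laptev \cite{BL} found potentials for which $N_-(\BH_{\a V})=O(\a)$ but \eqref{weyl} fails. Laptev and Solomyak \cite{LS} showed, for a wide class of $V\ge0$, that the upper and lower limits of $\a^{-1}N_-(\BH_{\a V})$ exceed $m$ by the corresponding limits for an auxiliary operator on the line. In these results the deviation from the Weyl law is always upwards.

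In fact, in the plane the Cwikel--Lieb--Rozenblum inequality is reversed:
\begin{equation}\label{gny}
N_-(\BH_{\a V})\ge c\,m\a .
\end{equation}
For $V\ge0$ this is due to Grigor'yan, Netrusov and Yau \cite{GNY}, who developed a method of Korevaar \cite{K}. Potentials of variable sign were treated in \cite{GNS}. The theorem of Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP} shows that the best constant is $c=1/2$. So, at an individual value of $\a$, one half of the Weyl term can be lost.

We show here that nothing is lost on the average in $\a$, and we find the potentials for which the average is smallest.

\subsection{Formulation of the main result}
Introduce the coupling thresholds
\[
\a_k(V)=\inf\{\a>0:\ N_-(\BH_{\a V})\ge k+1\},\qquad k=1,2,\dots,
\]
with the conventions $1/0=\infty$ and $1/\infty=0$. Under the condition \eqref{mass} there is a bound state for every $\a>0$, and
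\begin{equation}\label{count}
N_-(\BH_{\a V})=1+\#\{k:\ \a_k(V)<\a\}.
\end{equation}
Let $\nu_1\le\nu_2\le\dots$ be the sequence $2,2,2,6,\dots$, in which each number $l(l+1)$, $l\ge1$, occurs $2l+1$ times. These are the positive eigenvalues of the Laplacian on the unit sphere. The potentials
\begin{equation}\label{bubble}
V_*(x)=\frac{4mb^2}{(b^2+|x-x_0|^2)^2},\qquad b>0,\ x_0\in\R^2,
\end{equation}
satisfy \eqref{mass}, and $\a_k(V_*)=\nu_k/m$.

\begin{thm}\label{main}
Let $V\in L_1(\R^2)$ be real and satisfy \eqref{mass}. Then
\begin{equation}\label{sums}
\sum_{k=1}^n\frac1{\a_k(V)}\ \ge\ m\sum_{k=1}^n\frac1{\nu_k}\qquad\text{for every } n\ge1,
\end{equation}
and, for every $\a>0$,
\begin{equation}\label{aver}
\int_0^\a\bigl(N_-(\BH_{\beta V})-1\bigr)\frac{d\beta}{\beta^2}\ \ge\
\int_0^\a\bigl(N_-(\BH_{\beta V_*})-1\bigr)\frac{d\beta}{\beta^2}.
\end{equation}
If $V\ge0$ and \eqref{sums} is an equality for at least one $n$, then $V$ has the form \eqref{bubble}.
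\end{thm}

The right-hand side of \eqref{aver} equals
\[
m\sum_{l\ge1}(2l+1)\Bigl(\frac1{l(l+1)}-\frac1{m\a}\Bigr)_+=m\bigl(\ln(m\a)+O(1)\bigr),\qquad m\a\ge1.
\]
Its leading term is the one predicted by \eqref{weyl}, whereas the sharp form of \eqref{gny} gives only half of it. Averaging is necessary, because the inequality $N_-(\BH_{\a V})\ge N_-(\BH_{\a V_*})$ for all $\a$ would mean that the round sphere maximizes every eigenvalue, and this is false already for the second one (see \cite{KNPP}).

The theorem has the following geometric consequence.

\begin{cor}\label{geom}
Let $\l_1\le\l_2\le\dots$ be the positive eigenvalues of the Laplacian of a smooth Riemannian metric of area $4\pi$ on the two-sphere. Then
\begin{equation}\label{zeta}
\sum_{k=1}^n\l_k^{-s}\ge\sum_{k=1}^n\nu_k^{-s}
\end{equation}
for all $n\ge1$ and $s\ge1$, and also for $n=\infty$ and $s>1$. In each case equality holds only for the round metric.
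\end{cor}

For $n\le3$, the inequality \eqref{zeta} is the classical theorem of Hersch \cite{H}, whose possible extensions were discussed already by Berger \cite{Be}. At the other end, Morpurgo \cite{M1} showed that the regularized sum with $n=\infty$, $s=1$ is minimal for the round metric, and that this fact is the logarithmic Hardy--Littlewood--Sobolev inequality of \cite{CL,B}. He also conjectured that the round metric minimizes the trace of the heat kernel, and proved a local version of this \cite{M2}; see \cite{M3} for related trace inequalities. That conjecture would imply \eqref{zeta} for $n=\infty$, $s>1$. We prove this consequence, but not the conjecture itself. We know of no earlier proof of \eqref{sums} for any $n\ge4$.

For the Dirichlet problem, sums of reciprocal eigenvalues can be estimated by conformal transplantation \cite{PS,LM}. On the sphere the trial functions must be orthogonal to the constants, and Hersch's M\"obius normalization achieves this for only three of them. We proceed differently. We show that the left-hand side of \eqref{sums} is convex, up to an error that tends to zero, along the approximate geodesics in the space of K\"ahler potentials on the sphere. The geodesics were introduced by Mabuchi, Semmes and Donaldson (see \cite{D}), and the approximate ones were constructed by Chen \cite{C}. Proving a sharp inequality by convexity along such paths is an established method in K\"ahler geometry; see \cite{Bn,BB}, and \cite{CLP} for the use of approximate geodesics. The new ingredient is the convexity of the eigenvalue sums (Proposition \ref{convex}). It comes from two Parseval identities.

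\section{Auxiliary material}
\subsection{Reduction to the sphere}\label{sphere}
Since $\a_k(cV)=\a_k(V)/c$, we may assume that $m=1$. Let $\Sq$ be the unit sphere in $\R^3$. From now on $\D$, $\nabla$ and $\int$ refer to $\Sq$ with its standard metric, and all functions are real unless stated otherwise.

Using the stereographic projection, write $V(x)=4(1+|x|^2)^{-2}U$, where $U$ is a function on $\Sq$. Then $U\in L_1(\Sq)$ and $\int U=4\pi$. The Dirichlet integral is conformally invariant, so our form becomes
\begin{equation}\label{form}
\int\bigl(|\nabla u|^2-\a Uu^2\bigr).
\end{equation}
Its negative index on $C^\infty(\Sq)$ equals $N_-(\BH_{\a V})$. Indeed, there are smooth cut-off functions $0\le\chi\le1$ that vanish near the pole, tend to $1$ a.e., and satisfy $\int|\nabla\chi|^2\to0$. Multiplication by them changes \eqref{form} arbitrarily little on any finite-dimensional subspace of $C^\infty(\Sq)$.

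The form \eqref{form} is negative on the constants. If it is negative definite on a finite-dimensional subspace, then it remains so for all larger $\a$ and for slightly smaller $\a$. This justifies \eqref{count}. We put
\[
\mu_k(U)=\frac1{\a_k(V)},\qquad F_n(U)=\sum_{k=1}^n\mu_k(U),\qquad S_n=F_n(1)=\sum_{k=1}^n\frac1{\nu_k}.
\]
The inequality \eqref{sums} reads $F_n(U)\ge S_n$.

A M\"obius transformation $g$ acts on potentials by $U\mapsto(U\circ g)J_g$, where $J_g$ is its Jacobian. This action preserves $\int U$ and all $\mu_k(U)$. The orbit of $U=1$ consists of the functions
\[
\rho_\xi(y)=\frac{(1-|\xi|^2)^2}{|y-\xi|^4},\qquad y\in\Sq,\quad \xi\in\R^3,\ |\xi|<1,
\]
which correspond to the potentials \eqref{bubble} with $m=1$.

\subsection{Reduction to smooth positive potentials}
We call a potential $W$ on $\Sq$ \emph{regular} if it is smooth, $W>0$, and $\int W=4\pi$. For any smooth $W>0$, the numbers $1/\mu_k(W)$ are the positive eigenvalues of the problem $-\D u=\l Wu$.

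\begin{lem}\label{smooth}
Let $U\in L_1(\Sq)$, $\int U=4\pi$, and $\d>0$. There is a regular $W$ such that
\[
\mu_k(W)\le(1+\d)\mu_k(U)+\d\qquad\text{for all }k\ge1.
\]
If $U\ge0$, one can require in addition that $\|W-U\|_{L_1}\le\d$.
\end{lem}

\begin{proof}
Fix a small $\eta>0$. Choose $R>1$ so that $U_1=\min(U,R)$ satisfies $\|U-U_1\|_{L_1}<\eta$. Let $\sigma\in(0,\eta)$. Smoothing $U_1$ by the heat semigroup, we obtain a smooth $U_2\le R$ with $\|U_2-U_1\|_{L_1}<\sigma$.

If $U\ge0$, then $U_2>0$, and we set $W_1=U_2$. Otherwise we set $W_1=e^h$, where
\begin{equation}\label{pen}
\sigma\D h=e^h-U_2 .
\end{equation}
(This is the standard penalization of an obstacle problem; cf.\ \cite{Bm}.) Since $\int U_2>0$, the convex functional $\int(\frac\sigma2|\nabla h|^2+e^h-U_2h)$ is coercive on $H^1(\Sq)$, and its minimizer is a smooth solution of \eqref{pen}. At a maximum point of $h$ we have $e^h\le U_2$. So in both cases
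\[
0<W_1\le R,\qquad \int W_1=\int U_2=4\pi+O(\eta).
\]

Suppose that $\mu_k(W_1)\ge\eta$. Let $\CF$ be the span of the first $k+1$ eigenfunctions of $-\D u=\l W_1u$, the constant included. Take $u\in\CF$ with $\int W_1u^2=1$. Then $-\D u=W_1\tilde u$ with some $\tilde u\in\CF$, and
\[
\int|\nabla u|^2\le\frac1{\mu_k(W_1)}\le\frac1\eta,\qquad \int W_1\tilde u^2\le\frac1{\eta^2}.
\]
Hence $\|\D u\|_{L_2}^2\le R\eta^{-2}$, which bounds the oscillation of $u$. Together with the normalization this gives $\sup|u|\le C$, where $C$ denotes constants depending only on $R$ and $\eta$. The same bound, applied to $\tilde u\in\CF$, gives $\sup|\tilde u|\le C$.

In the case \eqref{pen} we have $h\le\ln R$ and $|he^h|\le C$, so that
\[
\int(W_1-U_2)u^2=\sigma\int h\,\D(u^2)=2\sigma\int h|\nabla u|^2-2\sigma\int he^hu\tilde u\le C\sigma .
\]
In the other case the left-hand side is zero. Therefore, if $\sigma$ is small enough,
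\[
\int Uu^2\ge\int U_1u^2\ge1-C\sigma\ge1-\eta .
\]
Thus \eqref{form} is negative definite on $\CF$ as soon as $\a(1-\eta)\mu_k(W_1)>1$. We have proved that
\[
\mu_k(W_1)\le\max\{\eta,\ (1-\eta)^{-1}\mu_k(U)\}\qquad\text{for all }k.
\]
It remains to take $\eta$ small and $W=4\pi W_1/\int W_1$.
\end{proof}

\subsection{The compact operator $\BB_W$}\label{oper}
Let $\CH$ be the space $H^1(\Sq)$ modulo constants, with the norm $\|u\|^2=\int|\nabla u|^2$. For a regular $W$, the form
\[
\bb_W[u,v]=\int Wuv-\frac1{4\pi}\int Wu\int Wv,\qquad \bb_W[u]=\bb_W[u,u],
\]
is well defined on $\CH$, and it generates a compact positive operator $\BB_W$. The eigenvalues of $\BB_W$ are $\mu_j=\mu_j(W)$. We write $\l_j=1/\mu_j$ and choose an orthonormal basis of eigenvectors $u_j$, represented by smooth functions with
\begin{equation}\label{eig}
-\D u_j=\l_jWu_j,\qquad\int Wu_j=0,\qquad \int Wu_j^2=\mu_j.
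\end{equation}
By Ky Fan's principle,
\begin{equation}\label{kyfan}
F_n(W)=\max\Bigl\{\sum_{i=1}^n\bb_W[v_i]:\ v_1,\dots,v_n\ \text{are orthonormal in }\CH\Bigr\}.
\end{equation}

Our trial systems are rotations of $u_1,\dots,u_n$. Let $x=(x_{ij})_{i\le n<j}$ be a square summable array. Define a skew-symmetric operator $\BA$ of finite rank by
\begin{equation}\label{rot}
\BA u_i=\sum_{j>n}x_{ij}u_j\quad(i\le n),\qquad \BA u_j=-\sum_{i\le n}x_{ij}u_i\quad(j>n).
\end{equation}
The vectors $e^{\BA}u_i$ are orthonormal. For $i\le n$ we have $\bb_W[u_i,\BA u_i]=0$ and $\bb_W[u_i,\BA^2u_i]=-\mu_i\|\BA u_i\|^2$. Hence
\begin{equation}\label{rotexp}
\sum_{i\le n}\bb_W[e^{\BA}u_i]=F_n(W)-\sum_{i\le n<j}(\mu_i-\mu_j)x_{ij}^2+O(\|\BA\|^3).
\end{equation}

\begin{lem}\label{bounds}
If $W$ is regular and $W\le R$, then $\sum_{i\le n}\l_i\int u_i^2\le C(n,R)$.
\end{lem}

\begin{proof}
Let $\bar u_i$ be the mean value of $u_i$ on $\Sq$. By the Poincar\'e inequality, $\int(u_i-\bar u_i)^2\le1/2$. By \eqref{eig}, $4\pi\bar u_i=-\int W(u_i-\bar u_i)$. So $\int u_i^2\le C(R)$.

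To bound $\l_n$, fix an $(n+1)$-dimensional space $\CF$ of polynomials on $\Sq$. The set $\{0\le W\le R,\ \int W=4\pi\}$ is weak-$*$ compact in $L_\infty$. The function $\int Wu^2$ is continuous on the product of this set with the unit sphere of $\CF$. It is positive there, because a non-zero element of $\CF$ vanishes only on a null set. Hence it is bounded away from zero, and the variational principle gives $\l_n\le C(n,R)$.
\end{proof}

\subsection{Approximate geodesics}
The following result is the case of the Riemann sphere in Chen's geodesic approximation lemma \cite[Lemma 7]{C}, together with his uniform estimate of the Laplacian. In precisely this form the equation is treated in \cite{CHe}. A dot denotes the derivative in $t$.

\begin{prop}\label{chen}
Let $W$ be regular, and let $\D\phi_1=W-1$. There is a number $R$ with the following property. For every sufficiently small $\vare>0$ there exists $\phi\in C^\infty([0,1]\times\Sq)$ such that $\phi(0,\cdot)=0$, $\phi(1,\cdot)=\phi_1$, and the functions $W_t=1+\D\phi(t,\cdot)$ satisfy
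\begin{equation}\label{geod}
0<W_t\le R,\qquad W_t\,\ddot\phi-|\nabla\dot\phi|^2=\vare .
\end{equation}
\end{prop}

Thus $W_t$ is a smooth path of regular potentials from $W_0=1$ to $W_1=W$. The bound $R$ does not depend on $\vare$.

\section{Proof of Theorem \ref{main}}
\subsection{Two sum rules}
Let $W$ be regular, $f\in C^\infty(\Sq)$ and $n\ge1$. Denote by $\nabla^\perp f$ the field $\nabla f$ rotated by the angle $\pi/2$, and put $\{f,u\}=\nabla^\perp f\cdot\nabla u$. Define
\[
a_{ij}=\int u_j\,\nabla f\cdot\nabla u_i,\qquad c_{ij}=\int u_j\{f,u_i\},\qquad e_{ij}=\int u_iu_j\,\D f .
\]
The field $\nabla^\perp f$ is divergence free, so integration by parts gives
\begin{equation}\label{sym}
\int\{f,u_i\}=0,\qquad c_{ij}=-c_{ji},\qquad e_{ij}=-(a_{ij}+a_{ji}).
\end{equation}
The second variation of $F_n$ will be expressed through the quantities
\begin{align}
T&=\sum_{i\le n}\Bigl\{\int|\nabla f|^2\bigl(W^{-1}|\nabla u_i|^2-\l_iu_i^2\bigr)-\frac1{4\pi}\Bigl(\int u_i\D f\Bigr)^2\Bigr\},\label{T}\\
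P(x)&=T+\sum_{i\le n<j}\bigl(2x_{ij}e_{ij}-(\mu_i-\mu_j)x_{ij}^2\bigr).\label{P}
\end{align}

\begin{lem}\label{key}
The array $x_{ij}=-\l_ia_{ji}$, $i\le n<j$, is square summable, and for this array
\begin{equation}\label{square}
P(x)=\sum_{i\le n<j}\Bigl(\mu_j(\l_ja_{ij}+\l_ia_{ji})^2+(\l_j-\l_i)c_{ij}^2\Bigr)\ge0.
\end{equation}
\end{lem}

\begin{proof}
The functions $(4\pi)^{-1/2}$ and $\l_j^{1/2}u_j$, $j\ge1$, form an orthonormal basis in $L_2(\Sq,W)$. Apply Parseval's identity to $W^{-1}\nabla f\cdot\nabla u_i$ and to $W^{-1}\{f,u_i\}$, and add the results. Since
\[
(\nabla f\cdot\nabla u_i)^2+\{f,u_i\}^2=|\nabla f|^2|\nabla u_i|^2,
\]
we obtain the first sum rule:
\begin{equation}\label{rule1}
\int W^{-1}|\nabla f|^2|\nabla u_i|^2=\frac1{4\pi}\Bigl(\int u_i\D f\Bigr)^2+\sum_{j\ge1}\l_j(a_{ij}^2+c_{ij}^2).
\end{equation}

There are no harmonic vector fields on $\Sq$. By the Hodge decomposition, the fields $\nabla u_j$ and $\nabla^\perp u_j$, $j\ge1$, therefore form an orthonormal basis in the space of square integrable vector fields. The coefficients of $u_i\nabla f$ in this basis are $a_{ji}$ and $-c_{ji}$. This gives the second sum rule:
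\begin{equation}\label{rule2}
\int|\nabla f|^2u_i^2=\sum_{j\ge1}(a_{ji}^2+c_{ji}^2).
\end{equation}
In particular, $x$ is square summable, and all the series below converge absolutely.

Substituting \eqref{rule1} and \eqref{rule2} into \eqref{T}, we get
\[
T=\sum_{i\le n}\sum_{j\ge1}\Bigl(\l_j(a_{ij}^2+c_{ij}^2)-\l_i(a_{ji}^2+c_{ji}^2)\Bigr).
\]
The summand is antisymmetric in $i,j$, so the terms with $j\le n$ cancel. By \eqref{sym}, the contribution of a pair $i\le n<j$ to $P(x)$ is $(\l_j-\l_i)c_{ij}^2$ plus
\begin{multline*}
\l_ja_{ij}^2-\l_ia_{ji}^2+2\l_ia_{ji}(a_{ij}+a_{ji})-(\l_i-\l_i^2\mu_j)a_{ji}^2\\
=\l_ja_{ij}^2+2\l_ia_{ij}a_{ji}+\l_i^2\mu_ja_{ji}^2=\mu_j(\l_ja_{ij}+\l_ia_{ji})^2 .
\end{multline*}
This proves \eqref{square}.
\end{proof}

\subsection{Convexity of $F_n$}

\begin{prop}\label{convex}
Let $W_t=1+\D\phi(t,\cdot)$, $0\le t\le1$, be a smooth path satisfying \eqref{geod}, and let $C=C(n,R)$ be the constant of Lemma \ref{bounds}. Then the function
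\[
G(t)=F_n(W_t)+C\vare t^2
\]
is continuous and convex on $[0,1]$.
\end{prop}

\begin{proof}
The operator $\BB_{W_t}$ depends smoothly on $t$ in the operator norm, so $G$ is continuous. Fix $t\in(0,1)$, and use the notation of the previous subsection with $W=W_t$ and $f=\dot\phi(t,\cdot)$. By \eqref{geod}, at this value of $t$,
\[
\dot W_t=\D f,\qquad \ddot W_t=\D\frac{|\nabla f|^2+\vare}{W}.
\]
Let $\dot\bb$, $\ddot\bb$ be the derivatives of the form $\bb_{W_t}$ in $t$. Since $\int Wu_j=0$, we have
\[
\dot\bb[u_i,u_j]=e_{ij},\qquad
\ddot\bb[u_i]=\int\ddot W_t\,u_i^2-\frac2{4\pi}\Bigl(\int u_i\D f\Bigr)^2 .
\]
By \eqref{eig}, $\D(u_i^2)=2|\nabla u_i|^2-2\l_iWu_i^2$. Integrating by parts and using Lemma \ref{bounds}, we find
\begin{equation}\label{second}
\sum_{i\le n}\ddot\bb[u_i]=2T+2\vare\sum_{i\le n}\int\bigl(W^{-1}|\nabla u_i|^2-\l_iu_i^2\bigr)\ge2T-2C\vare .
\end{equation}

Take the array $x$ from Lemma \ref{key} and the corresponding operator \eqref{rot}. The function
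\[
g(s)=\sum_{i\le n}\bb_{W_{t+s}}[e^{s\BA}u_i]
\]
is smooth near $s=0$. By \eqref{kyfan}, $g(s)\le F_n(W_{t+s})$, with equality at $s=0$. By \eqref{rotexp}, \eqref{second} and Lemma \ref{key},
\[
g''(0)=\sum_{i\le n}\ddot\bb[u_i]+\sum_{i\le n<j}\bigl(4x_{ij}e_{ij}-2(\mu_i-\mu_j)x_{ij}^2\bigr)\ge2P(x)-2C\vare\ge-2C\vare .
\]
Consequently,
\[
\liminf_{s\to0}\ s^{-2}\bigl(G(t+s)+G(t-s)-2G(t)\bigr)\ge0 .
\]
A continuous function with this property at every interior point is convex.
\end{proof}

Note that the proof does not require the eigenvalues to be simple.

\subsection{Proof of \eqref{sums} and \eqref{aver}}\label{proofmain}
Let $\CY_q$ be the space of spherical harmonics of degree $q$, and put $n_l=l(l+2)$. Assume first that $W$ is regular and $n=n_l$ with $l\ge1$.

Let $u_j^0$ be the basis \eqref{eig} for the potential $1$. The functions $u_1^0,\dots,u_n^0$ span $\CY_1\oplus\dots\oplus\CY_l$, and by the addition theorem
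\begin{equation}\label{add}
\sum_{i\le n}(u_i^0)^2\equiv\frac{S_n}{4\pi}.
\end{equation}
Join $1$ to $W$ by a path $W_t$ from Proposition \ref{chen}. By \eqref{kyfan} and \eqref{add},
\[
F_n(W_t)\ge\sum_{i\le n}\bb_{W_t}[u_i^0]=S_n-\frac1{4\pi}\sum_{i\le n}\Bigl(\int(W_t-1)u_i^0\Bigr)^2=S_n-O(t^2)
\]
as $t\to0$, with $\vare$ fixed. Hence the convex function $G$ of Proposition \ref{convex} has a non-negative right derivative at $t=0$, and so it is non-decreasing. This gives
\begin{equation}\label{mono}
F_n(W)\ge F_n(W_t)-C\vare,\qquad0\le t\le1,
\end{equation}
where $C$ does not depend on $\vare$. Taking $t=0$ and letting $\vare\to0$, we obtain $F_n(W)\ge S_n$.

Now let $n_{l-1}<n\le n_l$. The sequence $F_k(W)$, with $F_0=0$, is concave in $k$, while $S_k$ is affine for $n_{l-1}\le k\le n_l$. The difference $F_k(W)-S_k$ is non-negative at both ends of this interval, whose length is $2l+1$. Therefore
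\begin{equation}\label{between}
F_n(W)-S_n\ge\frac{F_{n_l}(W)-S_{n_l}}{2l+1}\ge0.
\end{equation}

For a general potential $U$, Lemma \ref{smooth} now gives $(1+\d)F_n(U)+n\d\ge S_n$ for every $\d>0$. This proves \eqref{sums}. Finally, by \eqref{count},
\[
\int_0^\a\bigl(N_-(\BH_{\beta V})-1\bigr)\frac{d\beta}{\beta^2}
=\sum_{k\ge1}\Bigl(\frac1{\a_k(V)}-\frac1\a\Bigr)_+
=\sup_{n\ge0}\Bigl(\sum_{k=1}^n\frac1{\a_k(V)}-\frac n\a\Bigr),
\]
so \eqref{aver} follows from \eqref{sums}.

\subsection{The case of equality}
We combine \eqref{mono} with a local estimate near the orbit $\{\rho_\xi\}$, in the manner of Bianchi and Egnell \cite{BE}. For a distribution $w$ that vanishes on the constants, put
\[
\|w\|_*=\sup\Bigl\{\int wv:\ v\in C^\infty(\Sq),\ \|v\|\le1\Bigr\}.
\]
This is a M\"obius invariant Hilbert norm, and the spaces $\CY_q$ are mutually orthogonal with respect to it. For a regular $W$, let
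\[
d(W)=\inf_{|\xi|<1}\|W-\rho_\xi\|_* .
\]

In the next two lemmas $n=n_l$, $l\ge1$, and $u_j=u_j^0$, $\mu_j=1/\nu_j$ correspond to the potential $1$. Constants may depend on $l$. For a smooth $w$ with $\int w=0$ we write $w=\D f$, so that $e_{ij}=\int wu_iu_j$. By the Poincar\'e inequality, for every fixed smooth $u$,
\begin{equation}\label{mult}
\Bigl|\int wuv\Bigr|\le C_u\|w\|_*\|v\|\qquad\text{whenever }\int v=0 .
\end{equation}
In particular, $\sum_je_{ij}^2\le C\|w\|_*^2$ for $i\le n$. Since $\mu_n>\mu_{n+1}$, the quadratic form
\[
Q(w)=\sum_{i\le n<j}\frac{e_{ij}^2}{\mu_i-\mu_j}-\frac1{4\pi}\sum_{i\le n}\Bigl(\int wu_i\Bigr)^2
\]
is bounded with respect to $\|\cdot\|_*$.

\begin{lem}\label{coerc}
There is $c>0$ such that $Q(w)\ge c\|w\|_*^2$ for all smooth $w$ orthogonal to $\CY_0\oplus\CY_1$.
\end{lem}

\begin{proof}
The form $Q$ is invariant under rotations. By Schur's lemma, $Q(w)=\sum_q\kappa_q\|w_q\|_*^2$, where $w_q$ is the component of $w$ in $\CY_q$. We must show that $\inf_{q\ge2}\kappa_q>0$.

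Let $w\in\CY_q$ with $q>2l$. Then $\int wu_i=0$ and $e_{ij}=0$ for $i,j\le n$. Since $\mu_i-\mu_j\le1/2$, it follows that
\[
Q(w)\ge2\sum_{i\le3}\sum_{j\ge1}e_{ij}^2=2\sum_{i\le3}\|wu_i\|_*^2 .
\]
The function $u_1^2+u_2^2+u_3^2$ is a positive constant. Hence, for $\int v=0$,
\[
\Bigl|\int wv\Bigr|=C\Bigl|\sum_{i\le3}\int(wu_i)(u_iv)\Bigr|\le C'\sum_{i\le3}\|wu_i\|_*\|v\| .
\]
So the numbers $\kappa_q$, $q>2l$, are bounded away from zero.

It remains to check that $\kappa_q>0$ for each $q\ge2$. Applying $\D$ to \eqref{add}, we see that $\sum_{i\le n}(|\nabla u_i|^2-\nu_iu_i^2)=0$. So for the potential $1$ the first integrals in \eqref{T} cancel, and $Q(\D f)=\max_xP(x)$. By Lemma \ref{key},
\[
Q(\D f)\ge\sum_{i\le n<j}(\nu_j-\nu_i)c_{ij}^2 .
\]
If $\kappa_q\le0$, it follows that $\{f,u\}\in\CY_0\oplus\dots\oplus\CY_l$ for all $f\in\CY_q$ and $u\in\CY_l$. By bilinearity this extends to complex harmonics. Take $z=y_1+\mathrm iy_2$, $f=z^q$ and $u=z^{l-1}y_3$. Then $\{f,u\}=\pm\mathrm i\,q\,z^{q+l-1}$ is a non-zero harmonic of degree $q+l-1>l$, a contradiction.
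\end{proof}

\begin{lem}\label{local}
There are $c,\d_0>0$ such that $F_n(W)\ge S_n+c\,d(W)^2$ for all regular $W$ with $d(W)\le\d_0$.
\end{lem}

\begin{proof}
When $\xi$ tends to a point of $\Sq$, the function $\rho_\xi$ tends to a point mass. Point evaluation is unbounded on $H^1(\Sq)$, so $\|W-\rho_\xi\|_*\to\infty$. Hence the infimum defining $d(W)$ is attained. After a M\"obius transformation we may assume that it is attained at $\xi=0$. Then $w=W-1$ satisfies $\|w\|_*=d(W)$. The derivatives of $\rho_\xi$ at $\xi=0$ span $\CY_1$, so $w$ is orthogonal to $\CY_0\oplus\CY_1$.

Represent the elements of $\CH$ by functions with zero mean. Then $\bb_W=\bb_1+\be$, where
\[
\be[u,v]=\int wuv-\frac1{4\pi}\int wu\int wv .
\]
Assume that $\|w\|_*\le1$. By \eqref{mult}, $|\be[u_j,v]|\le C_j\|w\|_*\|v\|$ for each $j$.

We also need a one-sided bound for $\be[v]$. Write $v=v'+v''$, where $v'$ is the projection of $v$ onto the span of $u_1,\dots,u_L$. Since $\bb_W\ge0$, we have $\be[v'']\ge-\bb_1[v'']$, and therefore
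\[
\be[v]=\be[v',v'+2v'']+\be[v'']\ge-\bigl(C_L\|w\|_*+\mu_{L+1}\bigr)\|v\|^2 .
\]
As $L$ is arbitrary, $\be[v]\ge-o(1)\|v\|^2$ when $\|w\|_*\to0$, uniformly in $v$ and $W$.

Take $x_{ij}=e_{ij}/(\mu_i-\mu_j)$ in \eqref{rot}, and put $v_i=e^{\BA}u_i$. Then $\|\BA\|\le C\|w\|_*$ and $v_i-u_i=\BA u_i+O(\|w\|_*^2)$. By \eqref{rotexp},
\[
\sum_{i\le n}\bb_1[v_i]=S_n-\sum_{i\le n<j}\frac{e_{ij}^2}{\mu_i-\mu_j}+O(\|w\|_*^3).
\]
Further, by \eqref{add} and the above bounds for $\be$,
\begin{align*}
\sum_{i\le n}\be[v_i]&=\sum_{i\le n}\bigl(\be[u_i]+2\be[u_i,v_i-u_i]+\be[v_i-u_i]\bigr)\\
&\ge-\frac1{4\pi}\sum_{i\le n}\Bigl(\int wu_i\Bigr)^2+2\sum_{i\le n<j}\frac{e_{ij}^2}{\mu_i-\mu_j}-o(\|w\|_*^2).
\end{align*}
Adding these relations and using \eqref{kyfan}, we get $F_n(W)\ge S_n+Q(w)-o(\|w\|_*^2)$. Now Lemma \ref{coerc} gives the result.
\end{proof}

Let $W$ be any regular potential. Along a path from Proposition \ref{chen}, the function $d(W_t)$ is continuous and passes from $0$ to $d(W)$. Choose $t$ with $d(W_t)=\min\{d(W),\d_0\}$. Apply \eqref{mono} and Lemma \ref{local}, and let $\vare\to0$. In view of \eqref{between}, we obtain, for every $n\ge1$,
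\begin{equation}\label{stab}
F_n(W)\ge S_n+c_n\min\{d(W),1\}^2,\qquad c_n>0.
\end{equation}

Suppose now that $U\ge0$ and $F_n(U)=S_n$. By Lemma \ref{smooth}, there are regular potentials $W^{(p)}\to U$ in $L_1$ with $\limsup F_n(W^{(p)})\le S_n$. By \eqref{stab}, $\|W^{(p)}-\rho_{\xi_p}\|_*\to0$ for some points $\xi_p$. Hence $\rho_{\xi_p}\to U$ in the sense of distributions. Passing to a subsequence, we may assume that $\xi_p\to\xi$. The case $|\xi|=1$ is impossible, since $U$ is not a point mass. So $U=\rho_\xi$, that is, $V$ has the form \eqref{bubble}. The proof of Theorem \ref{main} is complete.

\subsection{Proof of Corollary \ref{geom}}
By the uniformization theorem, the metric is isometric to the standard one multiplied by a regular function $W$, and then $\l_k^{-1}=\mu_k(W)$. Put $\theta_k=s\nu_k^{1-s}$; this is a positive non-increasing sequence. The convexity of $\mu\mapsto\mu^s$ and summation by parts give
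\begin{align*}
\sum_{k=1}^n(\l_k^{-s}-\nu_k^{-s})&\ge\sum_{k=1}^n\theta_k(\l_k^{-1}-\nu_k^{-1})\\
&=\sum_{k=1}^{n-1}(\theta_k-\theta_{k+1})\bigl(F_k(W)-S_k\bigr)+\theta_n\bigl(F_n(W)-S_n\bigr).
\end{align*}
By Theorem \ref{main} all the terms on the right are non-negative, and the last one is positive unless the metric is round. For $s>1$ and $n\ge4$ the right-hand side is at least $(\theta_3-\theta_4)(F_3(W)-S_3)$, where $\theta_3>\theta_4$. Letting $n\to\infty$, we obtain the assertion for $n=\infty$, including the case of equality.

\end{document}
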